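\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Wf}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\bU}{\bar U}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Prescribed singular sets on closed manifolds]
{On complete metrics of constant $Q$-curvature or scalar curvature with a prescribed singular set in a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed manifold of dimension $n\ge5$ with positive scalar curvature and positive $Q$-curvature, and let $\Lambda\subsetneq M$ be an infinite compact set. We prove that $M\setminus\Lambda$ carries a complete conformal metric with constant positive $Q$-curvature and positive scalar curvature if and only if a certain Bessel capacity of $\Lambda$ vanishes. The same method solves the positive singular Yamabe problem on every closed manifold of dimension $n\ge3$: if $\Lambda$ has at least two points, a complete conformal metric of constant positive scalar curvature exists on $M\setminus\Lambda$ if and only if the Yamabe constant is positive and $C_{1+2/n,\,n/2}(\Lambda)=0$. For finite $\Lambda$ this is due to Chen and Ma. We assume no regularity of $\Lambda$, no flatness or nondegeneracy of $g$, and no upper bound on $n$. The metrics are built from countably many Delaunay-type ends.
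\end{abstract}

\subjclass{Primary 53C18, 35J30; Secondary 35J61, 31C45}
\keywords{Singular Yamabe problem, $Q$-curvature, critical exponent, Delaunay ends, Wolff potential}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and let $\Lambda\subsetneq M$ be compact. This paper concerns positive solutions of
\begin{equation}\label{main}
\begin{cases}
P_gu=u^p\quad\text{in }M\setminus\Lambda,\\
u^{2/\gamma}g\ \text{ is complete on }M\setminus\Lambda,
\end{cases}
\qquad \gamma=\frac{n-2m}2,\quad p=\frac{n+2m}{n-2m},
\end{equation}
where $m\in\{1,2\}$ and $n>2m$. Write $J=R_g/(2n-2)$, $S=(\mathrm{Ric}_g-Jg)/(n-2)$ and
\begin{equation}\label{Q}
Q_g=-\Delta J-2|S|^2+\tfrac n2J^2 .
\end{equation}
For $m=1$, $P_g$ is the conformal Laplacian $L_g=-\Delta+\frac{n-2}2J$. For $m=2$, it is the Paneitz operator $\Delta^2+\operatorname{div}\big((4S-(n-2)Jg)\nabla\,\cdot\,\big)+\frac{n-4}2Q_g$. The equation in \eqref{main} says that $u^{2/\gamma}g$ has constant positive scalar curvature ($m=1$) or $Q$-curvature ($m=2$).

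For the round sphere with two punctures and $m=2$, we get $\Delta^2u=u^{\frac{n+4}{n-4}}$ in $\R^n\setminus\{0\}$. Guo, Huang, Wang and Wei \cite{GHWW} constructed Delaunay solutions of this equation with large period and proved that their scalar curvature is positive. Frank and K\"onig \cite{FK} showed that every singular solution is of Delaunay type, and K\"onig \cite{K} extended this to all integer orders. Delaunay solutions serve as building blocks for the following question, which for the scalar curvature on the sphere goes back to Schoen and Yau \cite{SY}.

\medskip
\centerline{\it For which pairs $(M,\Lambda)$ does \eqref{main} have a solution?}
\medskip

In the second order case, $\dim_{\mathcal H}\Lambda\le\frac{n-2}2$ is necessary \cite{SY,MQ}. Solutions were constructed by Schoen \cite{S} on the sphere, in particular for finite sets with at least two points, and by Mazzeo and Pacard \cite{MP1,MP2} for finite unions of disjoint smooth submanifolds. Recently Li and Zhang \cite{LZ} treated a class of closed subsets of the round sphere which need not be submanifolds. Chen and Ma \cite{CM} proved existence for every finite set with at least two points in every closed manifold with positive Yamabe constant. For one-point sets, see the work of Han, Jiang, Wang, Xiong and Zhang described in the introduction of \cite{K}. On the sphere, the analogous problems for negative and zero scalar curvature were solved in terms of capacities by Labutin \cite{La} and Karakhanyan \cite{Ka}.

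In the fourth order case, dimension bounds are proved in \cite{CHY,MQ}. Existence is known for smooth submanifolds of dimension in $(0,\frac{n-4}2)$ \cite{HS}, for finite subsets of the sphere \cite{AWY}, and for finite subsets of a nondegenerate manifold at which the Weyl tensor vanishes to high order \cite{ACORS}.

For a finite measure $\mu\ge0$ on $M$ and $\delta\ge0$, set
\[
\Wf^\mu_\delta(x)=\int_\delta^\infty\mu(B(x,r))^{1/\gamma}\,\frac{dr}{r^2}.
\]
We say that $\Lambda$ has \emph{zero $m$-capacity} if it carries no measure $\mu\ne0$ for which the Wolff potential $\Wf_0^\mu$ is bounded. By the Hedberg--Wolff theorem \cite[Section 4.5]{AH}, this means that in local charts the Bessel capacity $C_{\alpha,q}(\Lambda)$ vanishes, where
\[
(\alpha,q)=\Big(1+\frac2n,\frac n2\Big)\ \text{ if }m=1,\qquad
(\alpha,q)=\Big(\frac{n+4}{n-2},\frac{n-2}2\Big)\ \text{ if }m=2 .
\]
The condition holds if $\mathcal H^\gamma(\Lambda)<\infty$, and it implies $\dim_{\mathcal H}\Lambda\le\gamma$ \cite[Section 5.1]{AH}. We prove the following theorems.

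\begin{thm}\label{tQ}
Assume $n\ge5$, $R_g>0$ and $Q_g>0$, and let $\Lambda$ be infinite. The following are equivalent.
\begin{enumerate}
\item[(i)] $M\setminus\Lambda$ has a complete metric conformal to $g$ with constant positive $Q$-curvature and positive scalar curvature.
\item[(ii)] $M\setminus\Lambda$ has a complete metric conformal to $g$ with $Q\ge0$ and $R\ge0$.
\item[(iii)] $\Lambda$ has zero $2$-capacity.
\end{enumerate}
\end{thm}

\begin{thm}\label{tR}
Assume $n\ge3$, and let $\Lambda$ have at least two points. Then $M\setminus\Lambda$ has a complete metric conformal to $g$ with constant positive scalar curvature if and only if the Yamabe constant of $(M,g)$ is positive and $\Lambda$ has zero $1$-capacity.
\end{thm}

For finite $\Lambda$, existence in Theorem \ref{tR} is the theorem of \cite{CM} quoted above. The other existence statements come from the next result.

\begin{thm}\label{tE}
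Assume that $P_g$ is invertible and has a positive Green function. Suppose that either
\begin{enumerate}
\item[(a)] $\Lambda$ is infinite and has zero $m$-capacity, or
\item[(b)] $\Lambda$ is finite, and at some point of $\Lambda$ a covariant derivative of the Weyl tensor of order $k$, $0\le k<\gamma-2$, does not vanish.
\end{enumerate}
Then \eqref{main} has a positive solution $u\in C^\infty(M\setminus\Lambda)\cap L^p(M)$, which solves $P_gu=u^p$ on all of $M$ in the sense of distributions.
\end{thm}

Case (b) allows a single puncture. For $m=2$ we do not treat finite sets which violate (b). We expect the following to hold.

\medskip\noindent
{\bf Conjecture:} {\it If $R_g>0$ and $Q_g>0$, statement {\rm(i)} of Theorem \ref{tQ} holds for every finite $\Lambda$, except for one point in a conformally round sphere.}
\medskip

We describe the proof of Theorem \ref{tE}. At each of countably many points of $\Lambda$ we place a tower of bubbles, that is, an approximate Delaunay end with small neck. From far away a tower looks like a point charge. The charges are chosen so that their potential gives a complete metric, and the towers are balanced by Pohozaev identities.

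The main obstacle is the curvature of $M$. The other towers act on a top bubble of scale $\lambda$ with a force which may be as small as $\lambda^\gamma$, while the Weyl tensor may act with a force of order $\lambda^4$. In high dimensions the second force dominates. It may have the wrong sign, as it does in the noncompactness examples of \cite{B2}, and the points of $\Lambda$ may approach the zeros of the Weyl tensor at any rate. We show that, within a bounded factor of any prescribed scale, there is a scale at which a single Taylor term of the metric dominates. At such a scale the force has the right sign and can be balanced by moving the center of the top bubble. A bounded factor does not affect completeness.

Several ingredients come from earlier work. Chains of bubbles and their balancing are due to Schoen \cite{S}; see \cite{AWY} for towers in the integral formulation. The link between completeness and Wolff potentials is from \cite{La,Ka}. For $m=1$, the sign in Lemma \ref{lpos} is essentially due to Brendle \cite{B1}. Inequality \eqref{MV} is of the type studied by Maz'ya and Verbitsky \cite{MV}.

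Section 2 studies the force of the curvature on one bubble. The ends are chosen in Section 3. Theorem \ref{tE} is proved in Section 4, and Theorems \ref{tQ} and \ref{tR} in Section 5.

\section{The force of the curvature on one bubble}

We multiply $P$ by a positive constant so that the Euclidean operator $P_0$ satisfies
\[
P_0\bU=\bU^p\quad\text{for}\quad \bU=\bU_{\xi,\lambda}(y)=\Big(\frac{\lambda}{\lambda^2+|y-\xi|^2}\Big)^\gamma .
\]
Its fundamental solution is then $\kappa^{-1}|y|^{-2\gamma}$, where $\kappa=\int\bU_{0,1}^p$. We put
\[
\nu=\gamma-\tfrac18,\qquad s=\tfrac{p+1}p .
\]
Note that $\gamma p=n-\gamma$ and $1<s<2$. Since $2\gamma$ is a positive integer, $2\nu>\gamma$, and every integer smaller than $\gamma$ is at most $\nu-\frac38$.

The metric $g_0=\bU^{2/\gamma}|dy|^2$ is round. The operator $\bar\K f=\bU^{-1}P_0^{-1}(\bU^pf)$ acts on its spherical harmonics of degree $l$ as multiplication by $\prod_{0\le i<l}\frac{i+\gamma}{i+n-\gamma}$, which equals $1/p$ only for $l=1$. Hence $\mathcal L=P_0-p\bU^{p-1}$ is a Fredholm operator from $\dot H^m(\R^n)$ to its dual. Its kernel is spanned by the derivatives of $\bU$ in $(\xi,\lambda)$. Divided by $\bU$, these span the harmonics of degree one.

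If $h$ is a field of symmetric trace-free matrices, the metric $\exp(h)$ has volume form $dy$, and
\begin{equation}\label{E}
E_h(f,f'):=\int fP_{\exp(h)}f'\,dy=\sum_{|\alpha|,|\beta|\le m}\int c_{\alpha\beta}\,\partial^\alpha f\,\partial^\beta f'\,dy .
\end{equation}
Each $c_{\alpha\beta}$ is a sum of products of derivatives of $h$ of total order $2m-|\alpha|-|\beta|$, with coefficients which are smooth functions of $h$. We denote the derivatives of $E_h$ with respect to $h$ by $E'_h[\cdot]$ and $E''_h[\cdot,\cdot]$.

Let $H$ be symmetric, trace-free and smooth, with $|\partial^\alpha H|\le C_\alpha(1+|y|)^{\nu-|\alpha|}$. Since $\nu<\gamma$, the functional $E_0'[H](\bU,\cdot)$ is bounded on $\dot H^m$ and $E_0''[H,H](\bU,\bU)$ converges. Both are the limits of the corresponding quantities for the cut-offs of $H$ at radii tending to infinity. Consider the functional on metrics
\[
\mathcal I(g)=\frac12\int P_g1\,dv_g-\frac1{p+1}\mathrm{Vol}(g).
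\]
Its gradient at $g_0$ is a multiple of $g_0$ by symmetry, and vanishes because $P_{g_0}1=1$. Therefore
\begin{equation}\label{first}
E_0'[H](\bU,\bU)=0 .
\end{equation}
Differentiating \eqref{first} in $(\xi,\lambda)$, we see that $E_0'[H](\bU,\cdot)$ vanishes on $\ker\mathcal L$. So $\mathcal Lw_H=-E_0'[H](\bU,\cdot)$ has a solution $w_H\in\dot H^m$, and
\[
\mathcal M_H(\xi,\lambda):=-\tfrac14E_0''[H,H](\bU,\bU)-\tfrac12E_0'[H](\bU,w_H)
\]
does not depend on its choice. This is a quadratic form in $H$, whose derivative in a direction $\dot H$ is
\begin{equation}\label{dM}
-\tfrac12E_0''[H,\dot H](\bU,\bU)-E_0'[\dot H](\bU,w_H).
\end{equation}

Let $\mathbf H$ be the space of symmetric trace-free polynomial fields $H=\sum_{2\le d<\gamma}H_d$, where $H_d$ is homogeneous of degree $d$ and $H_d(y)y=0$. We give it the norm $\sum_d|H_d|$. For $H\in\mathbf H$ set
\[
q_H(z)=\mathcal M_H(z,1),\qquad \tilde q_H(z)=\frac{d}{dt}\Big|_{t=1}\mathcal M_H(tz,t).
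\]
We have $\mathcal M_H(\xi,\lambda)=\mathcal M_{H(\xi+\lambda\,\cdot)}(0,1)$. Thus $\partial_\alpha q_H(z)$ and $\tilde q_H(z)$ are given by \eqref{dM} with $\bU=\bU_{z,1}$ and with $\dot H=\partial_\alpha H$ and $\dot H=y\cdot\nabla H$ respectively. If $H$ is homogeneous of degree $d$, then $q_H$ is a polynomial of degree at most $2d$ and $\tilde q_H=2d\,q_H$.

\begin{lem}\label{lpos}
If $H\in\mathbf H\setminus\{0\}$ is homogeneous, then $q_H>0$ on $\R^n$.
\end{lem}

\begin{proof}
Fix $\bU=\bU_{z,1}$, and regard trace-free fields as endomorphisms on $(S^n,g_0)$. They have the $L^2$-orthogonal decomposition $H=H^{TT}+\mathcal DY$, where $H^{TT}$ is trace-free and divergence-free, and $\mathcal DY$ is the trace-free part of the Lie derivative of $g_0$ along a vector field $Y$.

First let $H$ be any smooth compactly supported trace-free field. The coefficient of $t^2$ in $\mathcal I\big((\bU+tw)^{2/\gamma}\exp(tH)\big)$ is stationary in $w$ at $w_H$, where it equals $-\mathcal M_H$. Hence $-2\mathcal M_H=\mathcal I''(k,k)$, where $k$ differs from $H$ by a conformal direction and is $\mathcal I''$-orthogonal to all conformal directions. Lie derivatives lie in the kernel of $\mathcal I''$. Along $g_t=g_0\exp(tH^{TT})$ the volume form is constant and $\partial_tJ=0$ at $t=0$. By \eqref{Q}, also $\partial_tQ=0$ at $t=0$. So $H^{TT}$ is $\mathcal I''$-orthogonal to the conformal directions, and
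\[
-2\mathcal M_H=\mathcal I''(H^{TT},H^{TT})=\frac12\frac{d^2}{dt^2}\Big|_{t=0}\int P_{g_t}1\,dv .
\]
If $K_0>0$ is the sectional curvature of $g_0$, then by \cite[4.60]{Be}
\[
\frac{d^2}{dt^2}\Big|_{t=0}\int R_{g_t}\,dv=-\frac12\int\big(|\nabla H^{TT}|^2+2K_0|H^{TT}|^2\big)dv .
\]
For $m=2$ we use $\int Q=\int(\frac n2-\frac2n)J^2-2|\mathring S|^2$, where the trace-free part $\mathring S$ vanishes at $t=0$, together with $\partial_t^2\int J^2=2J_{g_0}\partial_t^2\int J$ at $t=0$. In both cases we obtain
\[
\mathcal M_H(z,1)\ge c\,\|H^{TT}\|_{L^2(S^n)}^2,\qquad c>0 .
\]

Now let $H$ be as in the lemma, of degree $d$. Since $2d<n$, its cut-offs converge to $H$ in $L^2(S^n)$, so the last inequality still holds. It remains to exclude $H=\mathcal DY$. In that case $Y$ is smooth on $\R^n$ by ellipticity. Passing to its Taylor term of degree $d+1$, we get a homogeneous field $Y$ with
\[
H_{ij}=\partial_iY_j+\partial_jY_i-2\theta\delta_{ij},\qquad \theta=\tfrac1n\operatorname{div}Y .
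\]
The condition $Hy=0$ reads $d\cdot Y+\nabla(y\cdot Y)=2\theta y$. Its scalar product with $y$ gives $y\cdot Y=|y|^2\theta/(d+1)$. Its divergence then gives
\[
|y|^2\Delta\theta+(n-2)d(d-1)\theta=0 .
\]
The operator $|y|^2\Delta$ has nonnegative eigenvalues on homogeneous polynomials, and $d\ge2$. Hence $\theta=0$, $Y=0$ and $H=0$, a contradiction.
\end{proof}

\begin{lem}\label{lrad}
There are constants $\varrho_0\ge2$, $c_0>0$ and a neighborhood $\mathcal N\subset\mathbf H$ of the set of homogeneous elements of norm one, depending only on $n$ and $m$, with the following property. For each $H\in\mathcal N$ there is $\varrho\in[2,\varrho_0]$ such that $\tilde q_H\ge c_0$ on $\{|z|\le\varrho\}$ and
\[
|\nabla q_H(z)-\beta z|\ge c_0\qquad\text{whenever}\quad |z|=\varrho,\quad \beta\ge\frac{2\tilde q_H(z)}{1+\varrho^2}.
\]
\end{lem}

\begin{proof}
Let $H\neq0$ be homogeneous of degree $d$, and write $q=q_H>0$. Consider the semialgebraic set of points $z$ with $|z|\ge2$ at which $\nabla q(z)=\beta z$ for some $\beta\ge4d\,q(z)/(1+|z|^2)$. If it were unbounded, then by curve selection \cite{BCR} it would contain a $C^1$ curve $z(r)$, defined for large $r$, with $|z(r)|=r$. Along this curve
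\[
\frac{d}{dr}q(z(r))=\beta r\ge\frac{3d}{r}\,q(z(r)),
\]
so $q(z(r))\ge cr^{3d}$. This is impossible since $\deg q\le2d$.

Hence both inequalities hold for $H$ with some $\varrho$ and some positive constant. With half this constant they persist in a neighborhood of $H$. Finitely many such neighborhoods cover the compact set of homogeneous elements of norm one.
\end{proof}

We now use conformal normal coordinates \cite{LP}. For each $x\in M$ there are a metric $g_x=\psi_x^{2/\gamma}g$ with $\psi_x(x)=1$, and a chart $\{|y|<2r_0\}$ centered at $x$, in which
\[
g_x=\exp(h),\qquad \operatorname{tr}h=0,\qquad h=O(|y|^2),\qquad h(y)y=O(|y|^{n+1}).
\]
The determinant is made exactly one by a further conformal factor. The radius $r_0\le\frac12$ and all $C^k$ bounds are uniform in $x$. The Taylor terms $H_d$ of $h$ with $2\le d<\gamma$ belong to $\mathbf H$. Define
\[
e_x(\lambda)=\lambda^\nu+\sum_{2\le d<\gamma}|H_d|\lambda^d,\qquad H_{x,\lambda}=\frac1{e_x(\lambda)}\sum_{2\le d<\gamma}\lambda^dH_d .
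\]
By Taylor's formula, for $0<\lambda\le1$ and $\rho=\lambda+|y|$,
\begin{equation}\label{hb}
\begin{gathered}
|\partial^\alpha h(y)|\le C_\alpha\,\rho^{-|\alpha|}e_x(\rho),\\
e_x(t\lambda)\le t^\nu e_x(\lambda)\quad(t\ge1),\qquad e_x(t\lambda)\le t^{1/4}e_x(\lambda)\quad(t\le1).
\end{gathered}
\end{equation}

\begin{lem}\label{lscale}
There is $C_0=C_0(n,m)$ such that for all $x\in M$ and $\ell^*>0$ one can find $\ell\in[\ell^*/C_0,\ell^*]$ with $H_{x,\ell}\in\mathcal N$ or $e_x(\ell)\le2\ell^\nu$.
\end{lem}

\begin{proof}
There is $K=K(n,m)$ such that the conclusion holds as soon as one of the monomials in $e_x(\ell)$ is at least $K$ times each of the others. The exponents of two monomials differ by at least $3/8$. So their ratio lies in $[1/K,K]$ only for $\log\ell$ in an interval of length at most $6\log K$. The number of pairs is bounded in terms of $n$, and the lemma follows.
\end{proof}

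\section{Potential estimates and the choice of the ends}

In Sections 3 and 4 the hypotheses of Theorem \ref{tE} are in force. The constants $c,C$ depend only on $(M,g)$ and $m$, and $A\asymp B$ means $cB\le A\le CB$. We use a small parameter $\eta>0$, and $o(1)$ denotes a quantity which tends to zero with $\eta$, uniformly in all other choices.

Let $G$ be the Green function, $\G=P_g^{-1}$, and let $d(\cdot,\cdot)$ be the distance. By positivity and the standard parametrix construction,
\begin{equation}\label{G}
G\asymp d^{-2\gamma},\qquad |\nabla^kG|\le C_kd^{-2\gamma-k},\qquad \kappa\, d^{2\gamma}G\to1\ \text{ as }d\to0 .
\end{equation}
A \emph{potential} is a function $\G\mu$, where $\mu\ge0$ is a finite measure.

Fix a smooth cut-off $0\le\zeta\le1$ which is supported in $\{|y|<r_0\}$ and equals $1$ on $\{|y|\le r_0/2\}$. For $x\in M$, small $\lambda>0$ and $|z|\le\varrho_0$, let $\bU=\bU_{\lambda z,\lambda}$ in the chart at $x$. The \emph{bubble} with these data is the potential
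\[
U=\psi_x\,P_{g_x}^{-1}\big((\zeta\bU)^p\big).
\]
When we work in the chart at $x$ we use the metric $g_x$, and we divide all bubbles and solutions by $\psi_x$ without changing their names. This does not affect ratios, integrals of the form $\int U^pU'$, or
\[
\|f\|_{t,U}=\Big(\int|f|^tU^{p+1}\Big)^{1/t},\qquad \K f=U^{-1}\G(U^pf).
\]

Let $r=d(\cdot,x)$. For $0<\alpha<n<\beta$ we have the elementary bound
\[
\int d(x',\cdot)^{-\alpha}(\lambda+r)^{-\beta}\le C\lambda^{n-\beta}(\lambda+r(x'))^{-\alpha}.
\]
Together with \eqref{G} and H\"older's inequality, it gives
\begin{gather}
U\asymp\G(U^p)\asymp\lambda^\gamma(\lambda+r)^{-2\gamma},\qquad U/\bU\to1\ \text{ as }\lambda+r\to0,\label{U}\\
|\nabla^k\G f|\le C(\lambda+r)^{-k}U\qquad\text{if }|f|\le U^p,\ k\le2m-1,\label{grad}\\
\|\K f\|_\infty\le C\|f\|_{n,U}.\label{Kn}
\end{gather}
If $F=\G\mu$ is a potential, then $\int U^pF|f|=\int U\,\K|f|\,d\mu$. Hence
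\begin{equation}\label{UI}
\int U^pF\,|f|\le C\|f\|_{n,U}\int U^pF .
\end{equation}
By \eqref{hb}, $|P(\zeta\bU)-(\zeta\bU)^p|\le Ce_x(\rho)\rho^{-2m}\bU$ in the chart. Since $\nu<\gamma$ and $\G$ maps $L^s$ to $H^m\subset L^{p+1}$,
\begin{equation}\label{err}
\|U-\zeta\bU\|_{H^m}\le C\|P(\zeta\bU)-(\zeta\bU)^p\|_{L^s}\le Ce_x(\lambda).
\end{equation}

A \emph{tower} at $x_j$ with \emph{charge} $a_j=\ell_j^\gamma$ is a sum $W_j=\sum_{k=0}^NU_{j,k}$ of bubbles at $x_j$ with data $(\lambda_{j,k},z_{j,k})$, where $\lambda_{j,0}=\ell_j$ and $\lambda_{j,k+1}\le\lambda_{j,k}/2$. With $r=d(\cdot,x_j)$, summation of geometric series gives
\begin{equation}\label{tow}
\frac{c\,a_j}{(\ell_j+r)^{2\gamma}}\le W_j\le C\min\{a_jr^{-2\gamma},r^{-\gamma}\},\qquad \sum_{k\in A}U_{j,k}\le C\max_{k\in A}U_{j,k}
\end{equation}
for every set $A$ of indices. For a finite family of towers we write
\[
W=\sum_jW_j,\qquad V_j=W-W_j,\qquad V=\min_jV_j=W-\max_jW_j .
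\]

Let $0<\delta\le r_0$. A \emph{$\delta$-cloud} is a finite sum of point masses $\mu=\sum a_j\delta_{x_j}$, where the points $x_j$ are at mutual distance at least $\delta$ and $\Wf^\mu_\delta(x_j)\le\eta$ for all $j$. If $x_j$ is a point nearest to $x$, then $\mu(B(x,r))\le\mu(B(x_j,2r))$. Thus $\Wf_\delta^\mu\le2\eta$ on $M$, and consequently
\begin{equation}\label{cl}
\begin{gathered}
\ell_j\le\eta\delta,\qquad \mu(B(x,r))\le(2\eta r)^\gamma\quad(r\ge\delta),\\
\sum_ja_j\big(\delta+d(x,x_j)\big)^{-2\gamma}\le C(\eta/\delta)^\gamma .
\end{gathered}
\end{equation}
We write $|\mu|$ for the total mass.

\begin{lem}\label{lcloud}
Any towers whose charges form a $\delta$-cloud $\mu$ satisfy
\[
\G(V^p)\le C\eta^{2m}V,\qquad \int W^p\le C|\mu| .
\]
\end{lem}

\begin{proof}
Fix $j$. Let $\mu'$ be obtained by spreading each charge $a_i$, $i\ne j$, uniformly over $B_i=B(x_i,\delta/2)$. Then $\G\mu'\asymp\sum_{i\ne j}a_i(\delta+d(\cdot,x_i))^{-2\gamma}\le CV_j$. By \eqref{cl}, the function $\vartheta(x,r)=\mu'(B(x,r))^{1/\gamma}/r$ satisfies $\vartheta\le C\eta$ and $\int_0^\infty\vartheta\,dr/r\le C\eta$. Wolff's inequality \cite[Section 4.5]{AH}, applied in finitely many charts, states that
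\[
\int(\G\omega)^p\le C\iint_0^\infty\Big(\frac{\omega(B(x,r))}{r^\gamma}\Big)^{p-1}\frac{dr}r\,d\omega(x)
\]
for measures $\omega\ge0$. Since $\gamma(p-1)=2m\ge1$, it gives $\int(\G(1_B\mu'))^p\le C\eta^{2m}\mu'(B)$ for every ball $B$.

Fix $x$ and put $F(r)=\int_{d(x,\cdot)\ge r}d(x,\cdot)^{-2\gamma}d\mu'\le C(\eta/r)^\gamma$. On $B(x,r)$ we have $\G\mu'\le\G(1_{B(x,2r)}\mu')+CF(r)$. Therefore
\[
\G\big((\G\mu')^p\big)(x)\le C\int_0^\infty\Big(\eta^{2m}\frac{\mu'(B(x,2r))}{r^{2\gamma}}+r^{2m}F(r)^p\Big)\frac{dr}r .
\]
After integration by parts, the second term contributes $C\int r^{2m}F^{p-1}(-dF)\le C\eta^{2m}F(0)$. Hence
\begin{equation}\label{MV}
\G\big((\G\mu')^p\big)\le C\eta^{2m}\,\G\mu' .
\end{equation}

Outside the balls $B_i$, $i\neq j$, we have $V\le V_j\le C\G\mu'$. In $B_i$ we have both $V\le W_i+C\G\mu'$ and $V\le V_i\le C(\eta/\delta)^\gamma$. Thus
\[
V^p\le C(\G\mu')^p+C(\eta/\delta)^{2m}\sum_{i\ne j}1_{B_i}W_i .
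\]
By \eqref{G} and the triangle inequality,
\[
G(x,x')G(x',x'')\le CG(x,x'')\big(G(x,x')+G(x',x'')\big).
\]
Since $W_i$ is a potential, this yields $\G(1_{B_i}W_i)\le C\|\G1_{B_i}\|_\infty W_i\le C\delta^{2m}W_i$. So $\G(V^p)\le C\eta^{2m}V_j$ for every $j$, which is the first claim. Integrating it gives $\int V^p\le C\int W\le C|\mu|$. The second claim follows because $\int W_j^p\le Ca_j$.
\end{proof}

\begin{lem}\label{leq}
Let $K\ne\emptyset$ be compact with zero $m$-capacity. For each $\delta$ there is a $\delta$-cloud $\mu_\delta$ on $K$ with $\Wf_\delta^{\mu_\delta}\ge\eta/2$ on $K$, and $|\mu_\delta|\to0$ as $\delta\to0$.
\end{lem}

\begin{proof}
Let $E$ be a maximal $\delta$-separated subset of $K$. On the cube of masses $(a_x)_{x\in E}\in[0,(2\eta\delta)^\gamma]^E$, consider the map $a_x\mapsto a_x+\eta-\Wf_\delta^\mu(x)$, followed by the projection onto the cube. It has a fixed point by Brouwer's theorem. No coordinate of this point is maximal, because $\Wf^\mu_\delta(x)\ge a_x^{1/\gamma}/\delta$. So $\Wf_\delta^\mu\ge\eta$ on $E$, with equality where $a_x>0$.

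Each $x\in K$ is within $\delta$ of some $x'\in E$, and then $\Wf_\delta^\mu(x')\le2\Wf_\delta^\mu(x)$. Finally, the masses $|\mu_\delta|$ are bounded by \eqref{cl}. By Fatou's lemma, every weak limit as $\delta\to0$ is a measure on $K$ with $\Wf_0\le2\eta$, and so it is zero.
\end{proof}

\noindent{\bf Choice of the ends.}
We choose inductively $\delta_\sigma$-clouds $\mu_\sigma=\sum_{j\in I_\sigma}a_j\delta_{x_j}$ on $\Lambda$, $\sigma=1,2,\dots$, which we call generations. The symbols $W^\sigma$, $V^{\sigma}$, $W^{<\sigma}$, $V^{\le\sigma}$ and so on refer to arbitrary towers over the indicated generations. For $j\in I_\sigma$ put
\begin{equation}\label{tau}
b_j=W^{<\sigma}(x_j)+\sum_{i\in I_\sigma\setminus\{j\}}U_{i,0}(x_j),\qquad e_j=e_{x_j}(\ell_j),\qquad \tau_j=a_jb_j+e_j^2 .
\end{equation}
Note that $\tau_j\ge\ell_j^{2\nu}$. We shall arrange that, whatever the towers are,
\begin{equation}\label{alt}
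H_{x_j,\ell_j}\in\mathcal N\qquad\text{or}\qquad e_j^2\le\eta\,a_jb_j .
\end{equation}

In case (a), the first generation consists of two points of $\Lambda$ at a small distance $\delta_1$, with $\ell_1=\ell_2=2^{-1/\gamma}\eta\delta_1$. Then $a_jb_j\ge c\eta^{2\gamma}$, so \eqref{alt} holds if $\delta_1$ is small enough.

In case (b), the first generation consists of all points of $\Lambda$, and all later generations are empty. At one of the points, say $x_1$, some $H_d$ with $d<\gamma$ is not zero. Hence $H_{x_1,\ell_1}\in\mathcal N$ for all small $\ell_1$. For $j\neq1$ we have $b_j\ge ca_1$, and $2\nu>\gamma$. So \eqref{alt} holds if $\ell_j$ is given by Lemma \ref{lscale} and is small enough compared with $\ell_1$. All the scales are taken so small that $\mu_1$ is a cloud.

Now let $\sigma\ge2$. Choose $r_\sigma>0$ so small that
\begin{equation}\label{rs}
\ell_j^{2\nu/\gamma}\log\frac{\min\{\ell_j/2,1/\sigma\}}{r_\sigma}\ge1\qquad\text{for all } j\in I_{<\sigma}.
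\end{equation}
Let $K_\sigma$ be the set of points of $\Lambda$ at distance at least $r_\sigma$ from all $x_j$, $j\in I_{<\sigma}$. If $K_\sigma=\emptyset$, put $I_\sigma=\emptyset$. Otherwise take the $\delta_\sigma$-cloud on $K_\sigma$ given by Lemma \ref{leq}, and decrease each $\ell_j$ according to Lemma \ref{lscale}. The result is a $\delta_\sigma$-cloud $\mu_\sigma$ with $\Wf^{\mu_\sigma}_{\delta_\sigma}\ge\eta/(2C_0)$ on $K_\sigma$.

It remains to fix $\delta_\sigma\le\min\{r_\sigma,1/\sigma\}$. By \eqref{tow}, $W^1\ge V^1\ge ca_1$, and as long as $|\mu_\sigma|\le1$ there is $\Theta_\sigma$, independent of $\delta_\sigma$ and of the towers, such that
\[
V^{<\sigma}\le\Theta_\sigma,\qquad \min\{W^{<\sigma},W^\sigma\}\le\Theta_\sigma .
\]
The function $f_\sigma=p(3\Theta_\sigma)^{p-1}\min\{W^\sigma,2\Theta_\sigma\}$ is bounded independently of $\delta_\sigma$, and its integral is $O(|\mu_\sigma|)$. Since $|\mu_\sigma|\to0$ as $\delta_\sigma\to0$, we can take $\delta_\sigma$ so small that, for all towers,
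\begin{gather}
W^{<\sigma}\le(\eta/\delta_\sigma)^\gamma\ \text{ on }K_\sigma,\qquad 4\delta_\sigma^{2\nu-\gamma}\le\eta W^1,\qquad \G f_\sigma\le2^{-\sigma}\eta^{2m}V^1,\label{c1}\\
|\mu_\sigma|\le2^{-\sigma},\qquad \sigma|\mu_\sigma|^{1/\gamma}\le\frac\eta{4C_0},\qquad |\mu_\sigma|\,r_\sigma^{-\gamma}\le2^{-\sigma}\eta\min_{j\in I_{<\sigma}}\ell_j^{2\nu}.\label{c2}
\end{gather}
The second condition in \eqref{c1} gives \eqref{alt}. The first one and \eqref{cl} give $a_jb_j\le C\eta^{2\gamma}$. Hence $\tau_j=o(1)$ for all $j$.

\begin{lem}\label{lglob}
Any towers over the first $N$ generations satisfy $\G(V^p)\le C\eta^{2m}V$.
\end{lem}

\begin{proof}
We have
\[
V^{\le\sigma}=V^{<\sigma}+V^\sigma+\min\Big\{\max_{I_{<\sigma}}W_j,\ \max_{I_\sigma}W_j\Big\}.
\]
In particular $V\ge\sum_\sigma V^\sigma$. Where $V^\sigma\ge\Theta_\sigma$, we get $V^{\le\sigma}\le3V^\sigma$. Elsewhere $V^{\le\sigma}\le3\Theta_\sigma$ and $V^{\le\sigma}-V^{<\sigma}\le\min\{W^\sigma,2\Theta_\sigma\}$. Therefore
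\[
(V^{\le\sigma})^p\le(V^{<\sigma})^p+3^p(V^\sigma)^p+f_\sigma .
\]
Sum over $\sigma$, and use Lemma \ref{lcloud} and \eqref{c1}.
\end{proof}

\noindent{\bf The parameters.}
Fix $N\geq1$, and consider towers with $N+1$ bubbles over the first $N$ generations. Let $\varrho_j$ be the radius given by Lemma \ref{lrad} if $H_{x_j,\ell_j}\in\mathcal N$, and let $\varrho_j=2$ otherwise. The parameters are
\begin{equation}\label{par}
\theta_{j,k}\in[C_1^{-1},C_1]\ \ (0\le k<N),\qquad |z_{j,0}|\le\varrho_j,\qquad |z_{j,k}|\le1\ \ (1\le k<N),
\end{equation}
where $C_1=C_1(n,m)$ is fixed in Section 4. We put $z_{j,N}=0$ and define the scales by
\[
t_{j,k}:=\Big(\frac{\lambda_{j,k+1}}{\lambda_{j,k}(1+|z_{j,k}|^2)}\Big)^\gamma=\theta_{j,k}\tau_j .
\]
This is not circular: $\tau_j$ depends only on the earlier generations and on the top bubbles of its own generation. The towers depend continuously on the parameters, and $(\lambda_{j,k+1}/\lambda_{j,k})^\gamma\asymp\tau_j=o(1)$.

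For an interval $A$ of indices in the tower $j$, write $W_A=\sum_{k\in A}U_{j,k}$ and $W_A'=W-W_A$.

\begin{lem}\label{lext}
In the metric $g_{x_j}$,
\[
\sum_k\int U_{j,k}^p\,|V_j-b_j|=o(1)\,\tau_j,\qquad \sum_{k\in A}\int U_{j,k}^p\,W_A'\le C\tau_j .
\]
\end{lem}

\begin{proof}
Let $j\in I_\sigma$, $\delta=\delta_\sigma$ and $r=d(\cdot,x_j)$. If $i$ belongs to a later generation, then by \eqref{U}, \eqref{tow} and the symmetry of $G$,
\[
\sum_k\int U_{j,k}^pW_i\le C\sum_l\int r^{-\gamma}U_{i,l}^p\le Ca_i\,d(x_i,x_j)^{-\gamma}.
\]
By \eqref{c2}, the later generations contribute at most $C\eta\tau_j$ in total.

Let $F=W^{\le\sigma}-W_j$. Then $F(x_j)=(1+o(1))b_j$. By \eqref{grad}, $|\nabla F|\le CF/\delta$ on $B(x_j,\delta/2)$. Since $F$ is a potential, $\int_{B(x_j,t)}F\le Ct^nF(x_j)$ for all $t>0$. Moreover, $\sum_k\int U_{j,k}^p\le Ca_j$ and $\sum_kU_{j,k}^p\le Ca_j\ell_j^{2m}r^{-n-2m}$. Splitting the integral at $r=\sqrt\eta\,\delta$ and using $\ell_j\le\eta\delta$, we find
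\[
\sum_k\int U_{j,k}^p|F-F(x_j)|\le C(\sqrt\eta+\eta^m)\,a_jF(x_j).
\]
This proves the first claim. For the second, note in addition that
\begin{equation}\label{pair}
\int U_{j,k}^pU_{j,l}\le C(C\tau_j)^{|k-l|},
\end{equation}
and that at most $2i$ pairs $k\in A$, $l\notin A$ have $|k-l|=i$.
\end{proof}

\section{Existence of complete solutions: Proof of Theorem \ref{tE}}

We first solve the equation up to $n+1$ Lagrange multipliers for each bubble. Let $U$ be a bubble. Let $\omega_0,\dots,\omega_n$ be the standard orthonormal basis of the harmonics of degree one in $L^2(\bU^{p+1}dy)$, multiplied by $\zeta$. Put
\[
\Pi f=\sum_\alpha\omega_\alpha\int f\omega_\alpha U^{p+1},\qquad T=I-\K(p-\Pi).
\]

\begin{lem}\label{llin}
If the scale of $U$ is small, then $T$ is invertible on $L^\infty(M)$, and
\[
\|T^{-1}f\|_\infty\le C\|f\|_\infty,\qquad \|T^{-1}\K f\|_{s,U}\le C\|f\|_{s,U}.
\]
\end{lem}

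\begin{proof}
Suppose that along a sequence $\lambda\to0$, $\|f\|_\infty=1$ and $\|Tf\|_\infty\to0$. After rescaling, a subsequence of $f$ converges weakly-$*$ to some $f_\infty\in L^\infty(\R^n)$. By \eqref{G} and \eqref{U}, $\K(p-\Pi)f$ converges pointwise to $\bar\K(p-\bar\Pi)f_\infty$, where $\bar\Pi$ is the projection on the harmonics of degree one. Thus $f\to f_\infty$ almost everywhere, and $f_\infty=\bar\K(p-\bar\Pi)f_\infty$. The spectrum of $\bar\K$ shows that $f_\infty=0$. Then $\|f\|_{n,U}\to0$, and \eqref{Kn} gives $\|f\|_\infty\to0$, a contradiction. As $\K$ is compact, the first claim follows.

The operators $\K$ and $\Pi$ are symmetric with respect to $U^{p+1}dv$. The adjoint of $T$ has the inverse $I+(p-\Pi)T^{-1}\K$, which is uniformly bounded on $L^\infty$. Duality and interpolation give the second claim.
\end{proof}

We index the bubbles by $i=(j,k)$. Fix a continuous function $0\le\chi\le1$ which vanishes on $[0,\frac12]$ and equals $1$ on $[\frac34,1]$. Set
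\[
\chi_i=\chi\Big(\frac{W_j}W\Big)\frac{U_i^p}{\sum_lU_{j,l}^p},\qquad \chi_*=1-\sum_i\chi_i,\qquad \chi_A=\sum_{k\in A}\chi_{j,k}.
\]
At each point at most one $W_j$ exceeds $W/2$. With \eqref{tow} we obtain
\begin{equation}\label{chi}
\begin{gathered}
0\le\chi_*W^p\le(4V)^p,\qquad \chi_AW^p\le CW_A^p,\\
0\le1-\chi_A\le C(W_A'/W_A)^p\quad\text{where }W_A'\le W_A/3 .
\end{gathered}
\end{equation}

\begin{lem}\label{lproj}
For small $\eta$ there are functions $u$, $u_i$, and $\pi_i$ in the range of $\Pi_i$, depending continuously on the parameters \eqref{par}, such that
\begin{equation}\label{proj}
Pu_i=\chi_iu^p+U_i^p\pi_i,\qquad Pu=u^p+\sum_iU_i^p\pi_i .
\end{equation}
With $u_A=\sum_{k\in A}u_{j,k}$, we have $u_i=(1+o(1))U_i$ and $u-u_A=(1+o(1))W_A'$ pointwise. Moreover, for $i=(j,k)$,
\begin{equation}\label{en}
\|\pi_i\|_\infty+\|u_i-\zeta\bU_i\|_{H^m}\le C\big(e_{x_j}(\lambda_i)+\tau_j^{1/s}\big),\qquad \|\chi_iu^p-u_i^p\|_{L^s}\le C\tau_j^{1/s}.
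\end{equation}
\end{lem}

\begin{proof}
We look for $u_i=U_i(1+\phi_i)$ and $u=\sum u_i+V\phi_*$, with $\phi=(\phi_*,(\phi_i))$ small in the supremum norm, such that
\begin{gather*}
\phi_*=V^{-1}\G(\chi_*u^p),\qquad \phi_i=T_i^{-1}\K_i\mathcal R_i,\\
\mathcal R_i:=\chi_i\Big(\frac u{U_i}\Big)^p-\Big(\frac{\zeta\bU_i}{U_i}\Big)^p-p\phi_i .
\end{gather*}
If there is only one tower, then $V=\chi_*=0$ and $\phi_*$ is omitted. A solution of this system satisfies \eqref{proj} with $\pi_i=-\Pi_i\phi_i$. Since $V\le W_A'$, we have $|u-u_A-W_A'|\le2\|\phi\|W_A'$.

Put $\Gamma_i=\min\{1,(W-U_i)/U_i\}$ and $\Gamma_i'=|1-(\zeta\bU_i/U_i)^p|\le C$. By Lemma \ref{lext}, and by \eqref{err} with H\"older's inequality,
\[
\|\Gamma_i\|_{t,U_i}\le C\tau_j^{1/t}\quad(t\ge1),\qquad \|\Gamma_i'\|_{s,U_i}\le Ce_{x_j}(\lambda_i).
\]
In particular $\|\Gamma_i+\Gamma_i'\|_{n,U_i}=o(1)$. Distinguish the cases $W-U_i\le U_i/3$ and $W-U_i>U_i/3$. Then \eqref{chi} gives, for $\|\phi\|,\|\tilde\phi\|\le\epsilon\le\frac1{10}$,
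\begin{gather*}
|\chi_iu^p-u_i^p|\le CU_i^p\Gamma_i,\qquad |\mathcal R_i|\le C(\phi_i^2+\Gamma_i+\Gamma_i'),\\
|\mathcal R_i(\phi)-\mathcal R_i(\tilde\phi)|\le C(\epsilon+\Gamma_i)\|\phi-\tilde\phi\| .
\end{gather*}
By \eqref{chi} and Lemma \ref{lglob}, the right side of the equation for $\phi_*$ and its Lipschitz constant are at most $C\eta^{2m}$. By \eqref{Kn} and Lemma \ref{llin}, the system therefore defines a contraction of a fixed small ball, which maps $0$ to an element of norm $o(1)$. Its fixed point has norm $o(1)$ and depends continuously on the parameters.

Finally, Lemma \ref{llin} gives
\[
\|\phi_i\|_{s,U_i}\le C\|\mathcal R_i\|_{s,U_i}\le o(1)\|\phi_i\|_{s,U_i}+C\big(e_{x_j}(\lambda_i)+\tau_j^{1/s}\big).
\]
We absorb the first term on the right. This bounds $\pi_i$ and $\|P(u_i-U_i)\|_{L^s}=\|p\phi_i+\mathcal R_i+\pi_i\|_{s,U_i}$. With \eqref{err} we get \eqref{en}.
\end{proof}

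We now fix $j$, drop it from the notation, and work in the chart at $x_j$. We write $e(\cdot)=e_{x_j}(\cdot)$, $e=e(\ell)$ and $H=H_{x_j,\ell_j}$. Since $|Pu_k|\le CU_k^p$, the bounds \eqref{grad} apply to $u_k$. By \eqref{U} and elliptic estimates, for each fixed $K$,
\begin{equation}\label{C1}
|u_k-\bU_k|+\lambda_k|\nabla(u_k-\bU_k)|=o(1)\,U_k\qquad\text{on }\{|y|\le K\lambda_k\}.
\end{equation}
For $0\le k<N$ we consider two kinds of pairs $(A,X)$, each with a field $\dot h$:
\[
\begin{array}{llll}
\text{dilation:}&A=\{0,\dots,k\},&X=\gamma+y\cdot\nabla,&\dot h=y\cdot\nabla h;\\[2pt]
\text{translation:}&A=\{k\},&X=\lambda_k\partial_\alpha,&\dot h=\lambda_k\partial_\alpha h .
\end{array}
\]
Define
\[
\Phi(A,X)=-\sum_{l\in A}\int U_l^p\,\pi_l\,X(\zeta u_A)\,dy,\qquad \B=\tfrac12E_h'[\dot h].
\]
The quantity $E_h(f,f)$ is invariant when $h$ and $f$ are translated together, and under $(h,f)\mapsto(h(t\,\cdot),t^\gamma f(t\,\cdot))$. Hence $-\int Pf\,Xf=\B(f,f)$ for compactly supported $f\in H^{2m}$. If $f\geq0$, also $\int f^pXf=0$, because $\gamma(p+1)=n$. We apply this to $f=\zeta u_A$. By \eqref{grad}, the terms supported where $\zeta\neq1$ are $O(\ell^{2\gamma})=o(\tau)$. So \eqref{proj} yields the Pohozaev identity
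\begin{equation}\label{Poh}
\Phi(A,X)=\int(\chi_Au^p-u_A^p)\,X(\zeta u_A)\,dy+\B(\zeta u_A,\zeta u_A)+o(\tau).
\end{equation}
The next two lemmas evaluate the right side. It is essential that their errors are uniform in the length of $A$.

\begin{lem}\label{lint}
Up to an error $o(\tau)$, the integral in \eqref{Poh} equals $\gamma\kappa(t_k-ab)$ for the dilation, and $2\gamma\kappa\,t_k\,z_{k,\alpha}/(1+|z_k|^2)$ for the translation.
\end{lem}

\begin{proof}
Put $Y_l=p\bU_l^{p-1}X\bU_l$. We compare the integrand with $W_A'\sum_{l\in A}Y_l$ on $\{|y|<r_0\}$. By \eqref{grad}, \eqref{tow} and \eqref{chi}, both functions are bounded by $CW_A'\sum_{l\in A}U_l^p$. Let
\[
D_l=\{|y|\le K\lambda_l\}\cap\{W-U_l\le U_l/K\}.
\]
By \eqref{chi}, \eqref{C1} and Lemma \ref{lproj}, on $D_l$ their difference is at most $(CK^{-\min\{1,p-1\}}+o(1))W_A'U_l^p$. By Lemma \ref{lext}, the complement of $D_l$ has measure at most $CK^{-n}+CK\tau$ with respect to $U_l^{p+1}dv$. We apply \eqref{UI} to the potential $W_A'$ and sum over $l$ with Lemma \ref{lext}. Letting first $\eta\to0$ and then $K\to\infty$, we see that the integral equals
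\[
\sum_{l\in A}\int_{|y|<r_0}Y_l\,W_A'\,dy+o(\tau).
\]

Now $W_A'=V_j+\sum_{l'\notin A}U_{l'}$. By Lemma \ref{lext} we may replace $V_j$ by $b$. The integral $\int_{\R^n}Y_l$ equals $-\gamma\kappa\lambda_l^\gamma$ for the dilation and $0$ for the translation. So $V_j$ contributes $-\gamma\kappa ab+o(\tau)$ and $o(\tau)$ respectively.

By \eqref{pair}, the pairs with $|l-l'|\ge2$ contribute $O(\tau^2)$. The pair $(l,l')=(k,k-1)$ occurs only for the translation. It contributes $o(\tau)$, since $\int_{\R^n}Y_k=0$ and $|\nabla U_{k-1}|\le C\lambda_{k-1}^{-\gamma-1}$. For the pair $(k,k+1)$, we use \eqref{U}, dominated convergence at the scale $\lambda_k$, and $P_0X\bU_k=Y_k$. This gives
\[
\int_{|y|<r_0} Y_kU_{k+1}=\lambda_{k+1}^\gamma\int_{\R^n}Y_k\,|y|^{-2\gamma}+o(\tau)=\kappa\lambda_{k+1}^\gamma(X\bU_k)(0)+o(\tau).
\]
Finally $\lambda_{k+1}^\gamma\bU_k(0)=t_k$, and $X\bU_k/\bU_k$ at the origin equals $\gamma$ and $2\gamma z_{k,\alpha}/(1+|z_k|^2)$ respectively.
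\end{proof}

\begin{lem}\label{lcurv}
Up to an error $o(\tau)$, the term $\B(\zeta u_A,\zeta u_A)$ equals $-e^2\tilde q_H(z_0)$ for the dilation, $-e^2\partial_\alpha q_H(z_0)$ for the translation with $k=0$, and $0$ for the translation with $k\ge1$.
\end{lem}

\begin{proof}
For $l\in A$ put $\rho=\lambda_l+|y|$ and $|f|_l=\sum_{i\le m}\rho^{i-m}|\nabla^if|$. By \eqref{E} and \eqref{hb},
\begin{equation}\label{Bb}
|\B(f,f')|\le C\int e(\rho)\,|f|_l\,|f'|_l .
\end{equation}
The form $\B-\frac12E_0'[\dot h]$ obeys the same bound with $e(\rho)^2$ in place of $e(\rho)$. By Hardy's inequality, $\int|f|_l^2\le C\|\nabla^mf\|^2_{L^2}$.

Write $\zeta u_l=\zeta\bU_l+\varphi_l$. Each of these three functions satisfies $|\cdot|_l\le C\rho^{-m}\bU_l$. By \eqref{en}, $\|\varphi_l\|_{H^m}\le C(e(\lambda_l)+\tau^{1/s})$. By \eqref{hb}, for $K\ge0$,
\begin{equation}\label{tail}
\int_{K\lambda_l\le|y|\le r_0}e(\rho)^2\rho^{-2m}\bU_l^2\le C(1+K)^{-1/4}e(\lambda_l)^2 .
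\end{equation}

{\it Step 1. The lower bubbles.} For $l'<l$ in $A$, \eqref{Bb} and \eqref{hb} give
\[
|\B(\zeta u_{l'},\zeta u_l)|\le C\lambda_l^\gamma\int_{|y|<r_0} e(\rho)\rho^{-n}\,\bU_{l'}\le C(\lambda_l/\lambda_{l'})^\gamma e(\lambda_{l'}).
\]
The sum of these terms is at most $Ce\tau=o(\tau)$. Next, \eqref{first} applied to $\zeta\dot h$ shows that
\begin{equation}\label{canc}
E_0'[\dot h](\zeta\bU_l,\zeta\bU_l)=O(\lambda_l^{2\gamma})=o(1)\,e(\lambda_l)^2 .
\end{equation}
With \eqref{Bb}, \eqref{tail} and the Cauchy--Schwarz inequality we obtain
\begin{equation}\label{diag}
|\B(\zeta u_l,\zeta u_l)|\le Ce(\lambda_l)\big(e(\lambda_l)+\tau^{1/s}\big).
\end{equation}
We have $\sum_{l\ge1}e(\lambda_l)=o(e)$, $e^2\le\tau$ and $s<2$. So the terms with $l\ge1$ sum to $o(\tau)$.

{\it Step 2. The top bubble.} It suffices to prove the claimed formula for $\B(\zeta u_0,\zeta u_0)$ along a subsequence of an arbitrary sequence of data with $\eta\to0$. If $e^2/\tau\to0$, it follows from \eqref{diag}. So assume $e^2\ge c\tau$ for some $c>0$. Then $\tau^{1/s}=o(e)$.

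We rescale by $\ell$ and pass to a subsequence along which $H$ and $z_0$ converge, keeping their names for the limits. Since $\ell^{\lceil\gamma\rceil}=o(e)$, the fields $h(\ell\,\cdot)/e$ and $\dot h(\ell\,\cdot)/e$ converge locally smoothly to $H$ and $\dot H$. Here $\dot H=y\cdot\nabla H$ or $\dot H=\partial_\alpha H$. We may also assume that $\ell^\gamma\varphi_0(\ell\,\cdot)/e\rightharpoonup w$ in $\dot H^m(\R^n)$. Where $\zeta=1$, \eqref{proj} reads
\[
P\varphi_0=(u_0^p-\bU_0^p)+(\chi_0u^p-u_0^p)+U_0^p\pi_0-(P-P_0)\bU_0 .
\]
We divide by $e$ and pass to the limit, using \eqref{en} and \eqref{C1}. With $\bU=\bU_{z_0,1}$, we find
\[
\mathcal Lw+E_0'[H](\bU,\cdot)=\bU^{p-1}Z\qquad\text{for some }Z\in\ker\mathcal L .
\]
Testing with $Z$ shows that $Z=0$. So $w$ is an admissible choice of $w_H$.

By \eqref{canc}, \eqref{tail} and dominated convergence,
\[
e^{-2}\B(\zeta\bU_0,\zeta\bU_0)\to\tfrac12E_0''[H,\dot H](\bU,\bU),\qquad 2e^{-2}\B(\zeta\bU_0,\varphi_0)\to E_0'[\dot H](\bU,w).
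\]
Splitting \eqref{Bb} at $|y|=K\ell$, we get $|\B(\varphi_0,\varphi_0)|\le C\big(e((1+K)\ell)+K^{-1/8}\big)e^2$ for every $K\geq1$. Hence this term is $o(e^2)$. The lemma now follows from \eqref{dM}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{tE}}

\smallskip
{\it Step 1. Balancing.} For each tower, let $\Phi^0_k\in\R$ and $\Phi_k\in\R^n$ be the values of $\Phi$ for the dilation and for the $n$ translations. They are continuous in the parameters. Put $\mathcal T=\gamma\kappa ab+e^2\tilde q_H(z_0)$. By \eqref{Poh} and Lemmas \ref{lint} and \ref{lcurv},
\begin{align*}
\Phi_k^0&=\gamma\kappa\,\theta_k\tau-\mathcal T+o(\tau),\\
\Phi_0&=\frac{2\gamma\kappa\,\theta_0\tau}{1+|z_0|^2}\,z_0-e^2\nabla q_H(z_0)+o(\tau),\\
\Phi_k&=\frac{2\gamma\kappa\,\theta_k\tau}{1+|z_k|^2}\,z_k+o(\tau)\qquad(k\ge1).
\end{align*}
By \eqref{alt} and Lemma \ref{lrad}, for small $\eta$ the ratio $\mathcal T/(\gamma\kappa\tau)$ lies in $[2/C_1,C_1/2]$ for some $C_1=C_1(n,m)$. This fixes $C_1$, and we now fix a small $\eta$.

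Consider the map $(\theta_{j,k},z_{j,k})\mapsto(\theta_{j,k}-\Phi^0_{j,k},\,z_{j,k}-\Phi_{j,k})$, followed by the nearest point projection onto the product \eqref{par} of intervals and balls. By Brouwer's theorem it has a fixed point. There, each component of $\Phi$ either vanishes, or belongs to a boundary point of its factor and is an inward normal at this point.

The signs of $\Phi_k^0$ at $\theta_k=C_1^{\pm1}$ show that $\Phi^0_k=0$ for all $k$. For $k\ge1$ we have $z_k\cdot\Phi_k>0$ on $\{|z_k|=1\}$, so $\Phi_k=0$. Suppose that $\Phi_0\ne0$. Then $|z_0|=\varrho_j$ and $\Phi_0$ is a negative multiple of $z_0$. Since $\Phi_0^0=0$, this gives
\[
e^2\nabla q_H(z_0)=\beta z_0+o(\tau)\qquad\text{with}\quad \beta\ge\frac{2\mathcal T}{1+\varrho_j^2}\ge c\tau .
\]
It follows that $e^2\ge c\tau$, so $H\in\mathcal N$ by \eqref{alt}. Dividing by $e^2$, we contradict Lemma \ref{lrad}. Thus all components of $\Phi$ vanish.

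We claim that $\pi_k=0$ for $k<N$, and argue by induction on $k$. If $\pi_l=0$ for $l<k$, then $\int U_k^p\pi_kX(\zeta u_A)=0$ for the $n+1$ pairs $(A,X)$ of level $k$. By \eqref{C1} and Lemma \ref{lext}, $X(\zeta u_A)/U_k$ differs from $\zeta X\bU_k/\bU_k$ by $o(1)$ in the norm $\|\cdot\|_{1,U_k}$. The $n+1$ functions $X\bU_k/\bU_k$ form a basis of the harmonics of degree one, uniformly for $|z_k|\le\varrho_0$. Hence $\pi_k=0$.

\smallskip
{\it Step 2. The limit $N\to\infty$.} We have obtained functions $u^{(N)}$ with $W/2\le u^{(N)}\le2W$ and
\[
\big\|Pu^{(N)}-(u^{(N)})^p\big\|_{L^1}\le C\sum_j\lambda_{j,N}^\gamma\le C2^{-\gamma N}\sum_\sigma|\mu_\sigma|\to0 .
\]
Each $W^\sigma$ is bounded by the fixed function $C\sum_{j\in I_\sigma}d(\cdot,x_j)^{-\gamma}\in L^p$. By Lemma \ref{lcloud} and \eqref{c2}, $\|W^\sigma\|_{L^p}\le C2^{-\sigma/p}$. So the functions $(u^{(N)})^p$ are uniformly integrable. Since $\G$ is compact on $L^1$, a subsequence of $u^{(N)}$ converges in $L^p$ and almost everywhere to a function $u$ with $u=\G(u^p)$. By \eqref{tow}, $u$ is locally bounded outside $\Lambda$, and
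\begin{equation}\label{low1}
u\ge c\sum_ja_j\big(\ell_j+d(\cdot,x_j)\big)^{-2\gamma}.
\end{equation}
Hence $u$ is smooth and positive on $M\setminus\Lambda$. If $\lambda_{j,k+1}\le r=d(\cdot,x_j)\le\lambda_{j,k}$, then $U_{j,k}\ge c\lambda_{j,k}^{-\gamma}\ge c\tau_jr^{-\gamma}$. In the limit,
\begin{equation}\label{low2}
u\ge c\,\ell_j^{2\nu}\,d(\cdot,x_j)^{-\gamma}\qquad\text{on }B(x_j,\ell_j)\setminus\Lambda .
\end{equation}

\smallskip
{\it Step 3. Completeness.} Suppose that a divergent curve in $M\setminus\Lambda$ has finite length for $u^{2/\gamma}g$. Since $\inf u>0$, it converges to a point $x\in\Lambda$. The length $l_\sigma$ of its part inside $B(x,1/\sigma)$ tends to zero as $\sigma\to\infty$. For large $\sigma$ the curve meets each sphere $\partial B(x,r)$ with $r\le1/\sigma$.

If $x\in K_\sigma$, then \eqref{low1} gives $u\ge c\mu_\sigma(B(x,r))r^{-2\gamma}$ on $\partial B(x,r)$ for $r\ge\delta_\sigma$. By \eqref{c2},
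\[
l_\sigma\ge c\int_{\delta_\sigma}^{1/\sigma}\mu_\sigma(B(x,r))^{1/\gamma}\frac{dr}{r^2}\ge c\Big(\Wf^{\mu_\sigma}_{\delta_\sigma}(x)-\sigma|\mu_\sigma|^{1/\gamma}\Big)\ge\frac{c\eta}{4C_0}.
\]
If $x\notin K_\sigma$, then $d(x,x_j)<r_\sigma$ for some $j\in I_{<\sigma}$. By \eqref{low2}, $u\ge c\ell_j^{2\nu}r^{-\gamma}$ on $\partial B(x,r)$ for $r_\sigma\le r\le\ell_j/2$, and \eqref{rs} gives $l_\sigma\ge c$. Both cases contradict $l_\sigma\to0$. So $u^{2/\gamma}g$ is complete. \qed

\section{Capacity and positive scalar curvature: Proof of Theorems \ref{tQ} and \ref{tR}}

The two lemmas below are versions of known facts; compare \cite{SY,CHY,Ka,MQ}. We prove them in the form in which they are used.

\begin{lem}\label{lsup}
Let $v^{4/(n-2)}g$ be complete on $\Omega=M\setminus\Lambda$, with nonnegative scalar curvature. Then $\Lambda$ has measure zero, $v\in L^1(M)$, and $L_gv\ge0$ on $M$ in the sense of distributions.
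\end{lem}

\begin{proof}
We may replace $\Omega$ by one of its components. Let $B$ be a small ball which meets $\Omega$. After a conformal change, $g$ is scalar flat in $B$, so $v$ is superharmonic in $B\cap\Omega$. For $t>0$ let $w=(t-v)_+$ in $\Omega$ and $w=0$ on $\Lambda$.

By completeness there are compactly supported Lipschitz functions $0\le\phi_i\le1$ in $\Omega$ with $\phi_i\to1$ and $|\nabla\phi_i|_g\le v^{2/(n-2)}/i$. Thus $\nabla\phi_i\to0$ uniformly on $\{w>0\}$. Let $0\le\phi\in C_c^\infty(B)$. Caccioppoli's inequality with the cut-offs $\phi\phi_i$ shows that $\phi\nabla w\in L^2(B\cap\Omega)$. Testing $\Delta w\ge0$ with $\phi\phi_i$ and letting $i\to\infty$, we get $\int w\Delta\phi\ge0$.

So $t-w$ is superharmonic in $B$. It equals $\min\{v,t\}$ in $\Omega$ and $t$ on $\Lambda$. Its increasing limit as $t\to\infty$ is finite on $B\cap\Omega$, and is therefore superharmonic and locally integrable. In particular $B\cap\Lambda$ has measure zero. Since $M$ is connected, $\Lambda$ has no interior, so such balls cover $M$.
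\end{proof}

\begin{lem}\label{lnec}
Assume that $P_g$ has a positive Green function, $\Lambda$ has measure zero, and $u=\G\mu$ is a potential. If $u^{2/\gamma}g$ is a smooth complete metric on $M\setminus\Lambda$, then $\Lambda$ has zero $m$-capacity.
\end{lem}

\begin{proof}
Suppose that $\Lambda$ carries a measure $\omega\ne0$ with bounded Wolff potential. By the differentiation theorem for measures, $\sup_r\mu(B(x,r))/\omega(B(x,r))<\infty$ for $\omega$-almost every $x$. So $\Wf^\mu_0(x)<\infty$ for some $x\in\Lambda$.

Put $\vartheta(r)=\mu(B(x,r))^{1/\gamma}/r$. We use Jensen's inequality if $\gamma\ge1$. If $\gamma=\frac12$, we use Minkowski's inequality and the integrability of $d^{-2}$. In both cases
\[
r^{1-n}\int_{r\le d(\cdot,x)\le2r}u^{1/\gamma}\le C\Big(\sum_{i\ge0}2^{-i\gamma}\vartheta(2^{i+2}r)^\gamma\Big)^{1/\gamma}\le C\sum_{i\ge0}2^{-i/2}\vartheta(2^{i+2}r).
\]
Summing over dyadic $r$ gives $\int_{B(x,r_0)}u^{1/\gamma}d(\cdot,x)^{1-n}\le C\Wf_0^\mu(x)<\infty$. So along almost every short geodesic segment from $x$, the function $u^{1/\gamma}$ is integrable and almost every point lies outside $\Lambda$. Follow such a segment from a point outside $\Lambda$ towards $x$ until it first meets $\Lambda$. This is a divergent curve of finite length, a contradiction.
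\end{proof}

\noindent{\bf Proof of Theorem \ref{tR}}

\smallskip
Suppose that the metric $v^{4/(n-2)}g$ exists. By Lemma \ref{lsup}, $L_gv$ is a nonnegative measure on $M$, and it is not zero. Pairing it with the positive first eigenfunction of $L_g$ shows that the first eigenvalue is positive. So the Yamabe constant is positive, $L_g$ has a positive Green function, and $v$ is a potential. Lemma \ref{lnec} shows that $\Lambda$ has zero $1$-capacity.

The converse follows from Theorem \ref{tE} if $\Lambda$ is infinite, and from \cite{CM} if $\Lambda$ is finite. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{tQ}}

\smallskip
We use the following result of Gursky and Malchiodi \cite{GM}. If $R_g>0$ and $Q_g>0$, then $P_g$ is invertible with positive Green function, and $w^{4/(n-4)}g$ has positive scalar curvature for every smooth $w>0$ with $P_gw\ge0$. The implication (i)$\Rightarrow$(ii) is trivial.

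(iii)$\Rightarrow$(i). Let $u=\G(u^p)$ be given by Theorem \ref{tE}. Approximate $u^p$ in $L^1$ by smooth positive functions $f_i$ which agree with $u^p$ on a given ball compactly contained in $M\setminus\Lambda$. Then $\G f_i\to u$ smoothly inside this ball. Hence $\hat g=u^{4/(n-4)}g$ has $R_{\hat g}\ge0$. At a zero of $R_{\hat g}$, formula \eqref{Q} would give $Q_{\hat g}\le0$. So $R_{\hat g}>0$.

(ii)$\Rightarrow$(iii). Write the metric as $u^{4/(n-4)}g=v^{4/(n-2)}g$, so that $u=v^\theta$ with $\theta=\frac{n-4}{n-2}$. Let $L=L_g$. By Lemma \ref{lsup}, $v$ is a potential for $L$. Hence $u\in L^q$ for all $q<\frac n{n-4}$. By Lemma \ref{lnec} with $m=1$, $\dim_{\mathcal H}\Lambda\le\frac{n-2}2$. Fix $q$ so close to $\frac n{n-4}$ that its conjugate exponent satisfies $n-2q'>\frac{n-2}2$. Then $\mathcal H^{n-2q'}(\Lambda)=0$. So there are smooth functions $0\le\phi_i\le1$, equal to $1$ near $\Lambda$, with $\phi_i\to0$ in $W^{2,q'}$ \cite[Sections 3.3 and 5.1]{AH}.

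Since $R_g>0$, the bounded function $v_t=\min\{v,t\}$ satisfies $Lv_t\ge0$ on $M$. Testing with $\phi_i$ shows that the measure $Lv_t$ does not charge $\Lambda$. From
\[
u=\theta(1-\theta)\int_0^\infty v_t\,t^{\theta-2}\,dt
\]
we conclude that $Lu$ is a nonnegative function in $L^1(M)$. Put
\[
w=L^{-1}P_gu=Lu+L^{-1}(P_g-L^2)u .
\]
The operator $P_g-L^2$ has order two, so the last term is in $L^q$. Thus $w\in L^1$, and $w_t=\min\{w,t\}\in L^q$ for each $t>0$. In $M\setminus\Lambda$ we have $Lw=P_gu\ge0$, and therefore $Lw_t\ge0$. Test this with $(1-\phi_i)\phi$, where $0\le\phi\in C^\infty(M)$. Letting $i\to\infty$ and then $t\to\infty$, we obtain $P_gu=Lw\ge0$ on $M$. So $u$ is a potential for $P_g$, and Lemma \ref{lnec} with $m=2$ gives (iii). \qed

\begin{thebibliography}{99}
\bibitem{AH} D. R. Adams and L. I. Hedberg, \emph{Function spaces and potential theory}, Springer, 1996.
\bibitem{ACORS} J. H. Andrade, R. Caju, J. M. do \'O, J. Ratzkin and A. Silva Santos, \emph{Constant $Q$-curvature metrics with Delaunay ends: the nondegenerate case}, arXiv:2110.05234.
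\bibitem{AWY} J. H. Andrade, J. Wei and Z. Ye, \emph{Complete metrics with constant fractional higher order $Q$-curvature on the punctured sphere}, arXiv:2307.03700.
\bibitem{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem{B1} S. Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. 170 (2007).
\bibitem{B2} S. Brendle, \emph{Blow-up phenomena for the Yamabe equation}, J. Amer. Math. Soc. 21 (2008).
\bibitem{CHY} S.-Y. A. Chang, F. Hang and P. C. Yang, \emph{On a class of locally conformally flat manifolds}, Int. Math. Res. Not. (2004).
\bibitem{CM} H. Chen and L. Ma, \emph{Complete conformal metrics of constant positive scalar curvature with prescribed isolated singularities}, arXiv:2610.31058.
\bibitem{FK} R. L. Frank and T. K\"onig, \emph{Classification of positive singular solutions to a nonlinear biharmonic equation with critical exponent}, Anal. PDE 12 (2019).
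\bibitem{GHWW} Z. Guo, X. Huang, L. Wang and J. Wei, \emph{On Delaunay solutions of a biharmonic elliptic equation with critical exponent}, J. Anal. Math. 140 (2020).
\bibitem{GM} M. J. Gursky and A. Malchiodi, \emph{A strong maximum principle for the Paneitz operator and a non-local flow for the $Q$-curvature}, J. Eur. Math. Soc. 17 (2015).
\bibitem{HS} A. Hyder and Y. Sire, \emph{Singular solutions for the constant $Q$-curvature problem}, arXiv:1911.11891.
\bibitem{Ka} A. Karakhanyan, \emph{Singular Yamabe problem for scalar flat metrics on the sphere}, arXiv:1711.01669.
\bibitem{K} T. K\"onig, \emph{Classification and non-degeneracy of Delaunay-type solutions to the polyharmonic Yamabe equation}, arXiv:2612.02331.
\bibitem{La} D. A. Labutin, \emph{Thinness for scalar-negative singular Yamabe metrics}, arXiv:math/0506226.
\bibitem{LP} J. M. Lee and T. H. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987).
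\bibitem{LZ} W. Li and H. Zhang, \emph{Singular Yamabe metrics on complements of closed sets}, arXiv:2610.21963.
\bibitem{MQ} S. Ma and J. Qing, \emph{Linear potentials and applications in conformal geometry}, arXiv:2209.02823.
\bibitem{MV} V. G. Maz'ya and I. E. Verbitsky, \emph{Capacitary inequalities for fractional integrals, with applications to partial differential equations and Sobolev multipliers}, Ark. Mat. 33 (1995).
\bibitem{MP1} R. Mazzeo and F. Pacard, \emph{A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis}, J. Differential Geom. 44 (1996).
\bibitem{MP2} R. Mazzeo and F. Pacard, \emph{Constant scalar curvature metrics with isolated singularities}, Duke Math. J. 99 (1999).
\bibitem{S} R. Schoen, \emph{The existence of weak solutions with prescribed singular behavior for a conformally invariant scalar equation}, Comm. Pure Appl. Math. 41 (1988).
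\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988).
\end{thebibliography}

\end{document}
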